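\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{formula}[theorem]{Formula}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape\ }{\par\medskip}
\newcommand{\nw}{{\textnormal{new}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ff}{\mathfrak f}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Weight One Newspaces with Real Nebentypus: A Dimension Bound on Average over the Level}
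\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dimension of $S_k^{\nw}(\Gamma_0(N),\chi)$ is known explicitly for $k\ge2$, but not for $k=1$. In weight one, the best known general bound is $O(N^{6/7+\eps})$, proved by Michel and Venkatesh in 2002. The exponent $6/7$ comes from the icosahedral forms. We lower it to $3/4$, unconditionally, on average over the level for real $\chi$. In particular, $\dim S_1(\Gamma_1(p))\le p^{3/4+\eps}$ for almost all primes $p$. We also improve on $6/7$ on average over the squarefree levels in any interval $(X,X+X^{5/14+\eps}]$. The main tool is a summation formula over the level, which exchanges Hecke eigenvalues at $a^2$ for Fourier coefficients at $a$.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge1$, $k\ge1$, and let $\chi$ be a Dirichlet character modulo $N$. When $k\ge2$, the dimension of the newspace $S_k^\nw(\Gamma_0(N),\chi)$ is an explicit combination of multiplicative functions. This was shown by Martin \cite{martin} for trivial $\chi$ and by Ross \cite{ross} for all $\chi$. When $k=1$, the Riemann--Roch theorem and the trace formula give no such expression, and even the order of magnitude of the dimension is unknown.

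By Deligne and Serre \cite{DS}, a weight one newform corresponds to a two-dimensional Artin representation. The form is called dihedral, tetrahedral, octahedral, or icosahedral according to the projective image of this representation. The last three types are called exotic. A given newspace contains $O(N^{1/2+\eps})$ dihedral newforms, and exotic newforms are expected to be much rarer.

Duke \cite{duke} proved the first power saving: the dimension at prime level $p$ is $O(p^{11/12}\log^4p)$. Michel and Venkatesh \cite{MV} then bounded the numbers of tetrahedral, octahedral, and icosahedral newforms by $O(N^{2/3+\eps})$, $O(N^{4/5+\eps})$, and $O(N^{6/7+\eps})$. The octahedral bound has since been improved considerably, by Ellenberg \cite{ellenberg}, Kl\"uners \cite{kluners}, and Bhargava and Ghate \cite{BG}. These works use class field theory or the parametrization of quartic rings, and do not apply to icosahedral forms. To our knowledge the exponent $6/7$ has not been improved, even on average over prime levels.

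We improve it on average for real characters. This includes every icosahedral form of prime level.

\begin{theorem}\label{thm:main}
For all $X\ge2$ and $\eps>0$,
\[
\sum_{N\le X}\ \sum_{\substack{\chi \bmod N\\ \chi\text{ real}}}\dim S_1^\nw(\Gamma_0(N),\chi)\ll_\eps X^{7/4+\eps}.
\]
The same bound holds for the full spaces $S_1(\Gamma_0(N),\chi)$.
\end{theorem}

The bound of \cite{MV} gives $X^{13/7+\eps}$ here. The expected size is $X^{3/2+o(1)}$, the contribution of the dihedral forms, and we do not reach it. At prime level the restriction on the character can be removed.

\begin{corollary}\label{cor:prime}
We have $\sum_{p\le X}\dim S_1(\Gamma_1(p))\ll_\eps X^{7/4+\eps}$. Hence for $0<\eta<1$, we have $\dim S_1(\Gamma_1(p))\le p^{3/4+\eta}$ for all but $O_{\eps,\eta}(X^{1-\eta+\eps})$ primes $p\le X$.
\end{corollary}

We do not improve on $6/7$ at an individual level. However, a short average is enough.

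\begin{theorem}\label{thm:short}
For $X\ge2$ and $1\le\Delta\le X$,
\[
\sum_{\substack{X<N\le X+\Delta\\ N\text{ squarefree}}}\ \sum_{\substack{\chi \bmod N\\ \chi\text{ real}}}\dim S_1^\nw(\Gamma_0(N),\chi)\ll_\eps X^{23/26+\eps}\Delta^{12/13}.
\]
\end{theorem}

This saves a power of $X$ over $\Delta X^{6/7}$ as soon as $\Delta\ge X^{5/14+\eta}$ for some $\eta>0$.

Theorem \ref{thm:main} follows from a large sieve inequality. Given a level $N$, let $q$ be the product of the odd primes exactly dividing $N$, and let $W=\operatorname{lcm}(4,N/q)$. Then $W$ is powerful (every prime dividing it does so at least twice), $(W,q)=1$, and $N\mid Wq\mid4N$. Let $\cB(W,q)$ be the set of weight one newforms $f=\sum\lambda_f(n)e(nz)$ with real nebentypus whose level gives the pair $(W,q)$. Here $e(z)=e^{2\pi iz}$.

\begin{theorem}\label{thm:sieve}
Let $A,Q\ge1$, let $W$ be a powerful multiple of $4$, and let $\xi=(\xi_a)_{1\le a\le A}$ be complex numbers. Then
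\[
\sideset{}{'}\sum_{Q\le q<2Q}\ \sum_{f\in\cB(W,q)}\Big|\sum_{a}\xi_a\lambda_f(a^2)\Big|^2\ll_\eps (WQA)^\eps\, WQ\Big(\Big(Q+\frac{A^2}{Q^2}\Big)\|\xi\|_2^2+(Q+A)^{1/2}\|\xi\|_1^2\Big),
\]
where $q$ is restricted to be coprime to every $a$ with $\xi_a\ne0$.
\end{theorem}

Applying Weil's bound at each level, as in \cite{MV}, gives $Q\|\xi\|_2^2+A\|\xi\|_1^2$ for the last factor. Icosahedral forms are detected by sequences $\xi$ that are as sparse as the sixth powers. For these, replacing $A$ by $A^{1/2}$ is what moves the exponent from $6/7$ to $3/4$.

The proof goes as follows. We majorize the sum over $f$ by the norm of a Poincar\'e series with values in the Weil representation on $\C[\Z/q\Z]$. For the coefficients $\lambda_f(a^2)$, the level $q$ then appears \emph{linearly} in the phase of the resulting exponential sums. Poisson summation in $q$ turns these into Kloosterman sums $S(-ha,b;c)$ twisted by $\leg hc$, where $h$ is the dual variable. Such sums belong to level about $|h|$ and involve $a,b$ rather than $a^2,b^2$. Weil's bound is applied only at that stage.

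Several ingredients are taken from earlier work. The detection of exotic forms by relations among Hecke eigenvalues is due to Duke \cite{duke}, and its combination with Weil's bound to Michel and Venkatesh \cite{MV}. Passing to a dual level goes back to Deshouillers and Iwaniec \cite{DI}, who do so by switching divisors; see also \cite{BCL}. Our use of Poincar\'e series on $\mathrm{SL}_2(\R)$, and of Cauchy--Schwarz between two of them, follows ideas in \cite{CPS}, \cite{DFI}, and \cite{GM}.

Here is an outline. Section \ref{sec:dim} treats the dihedral forms and records how exotic forms are detected. Section \ref{sec:poincare} sets up Poincar\'e series, and Section \ref{sec:formula} proves the summation formula over the level. Section \ref{sec:dual} estimates the dual side, and Section \ref{sec:sieve} proves Theorem \ref{thm:sieve}. Theorem \ref{thm:main} and Corollary \ref{cor:prime} are proved in Section \ref{sec:large}, and Theorem \ref{thm:short} in Section \ref{sec:short}. Two computations are deferred to the appendix.

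Throughout, $\eps>0$ is arbitrarily small and may change from line to line, and implied constants may depend on it. We write $v_p$ for the $p$-adic valuation, $\tau$ for the divisor function, $\omega(n)$ for the number of primes dividing $n$, and $\rad n$ for their product. Matrices are written $\gamma=\mat\alpha\beta c\delta$.

\section{The dimension of $S_1^\nw(\Gamma_0(N),\chi)$}\label{sec:dim}

We use four standard results.

\begin{enumerate}
\item[(F1)] A weight one newform $f$ of level $N$ and nebentypus $\chi$ has an irreducible Artin representation $\sigma_f$ of conductor $N$ and determinant $\chi$, with $\operatorname{tr}\sigma_f(\mathrm{Frob}_p)=\lambda_f(p)$ for $p\nmid N$ \cite{DS}.
\item[(F2)] Such a form satisfies $\int_{\Gamma_0(N)\backslash\mathbb H}|f|^2y^{-1}\,dx\,dy\ll N^{1+\eps}$. This follows from the Rankin--Selberg method and $|\lambda_f(n)|\le\tau(n)$; see \cite{duke,MV}.
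\item[(F3)] For a real character $\psi$ modulo $c$, the sum $S_\psi(m,n;c)=\sum^*_{x\bmod c}\psi(x)e((mx+n\bar x)/c)$ is $\ll c^{1/2+\eps}(m,c)^{1/2}$. This is due to Weil and Sali\'e for prime $c$. It is elementary for higher prime powers, since the conductor of $\psi$ then divides $p$ or $8$; see \cite[Chapters 11 and 12]{IK}. We omit $\psi$ when it is trivial.
\item[(F4)] Let $\lambda(n)$ be the normalized Hecke eigenvalues of a holomorphic cusp form, a Maass cusp form, or a unitary Eisenstein series, of level $R$, any nebentypus, and Casimir eigenvalue $\lambda_\infty$. Then $\sum_{n\le K,\,(n,R)=1}|\lambda(n)|^2\ll K(KR(1+|\lambda_\infty|))^\eps$ \cite{iwaniec,li}.
\end{enumerate}

If $p$ exactly divides $N$, then by (F1) the inertia group at $p$ acts nontrivially and fixes a line. So $\chi$ is ramified at $p$. In particular $p\ne2$, and for real $\chi$ the component at $p$ is the Legendre symbol. By quadratic reciprocity, the nebentypus of any $f\in\cB(W,q)$ can therefore be written as
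\begin{equation}\label{eq:chi1}
\chi(\delta)=\chi_1(\delta)\leg q\delta\qquad\text{for }(\delta,Wq)=1,
\end{equation}
where $\chi_1$ is one of the $O(W^\eps)$ real characters modulo $W$.

The count of dihedral forms is well known (see \cite{MV}), and we recall the argument.

\begin{lemma}\label{lem:dihedral}
There are $O(N^{1/2+\eps})$ dihedral newforms of level $N$ and nebentypus $\chi$.
\end{lemma}

\begin{proof}
Here $\sigma_f$ is induced from a ray class character of conductor $\mathfrak m$ of a quadratic field of discriminant $D$, with $|D|\,\mathrm N\mathfrak m=N$. There are $O(N^\eps)$ pairs $(D,\mathfrak m)$. The determinant $\chi$ fixes the character on the positive integers coprime to $N$. These occupy $\gg(\mathrm N\mathfrak m)^{1/2-\eps}$ classes modulo $\mathfrak m$, because the least positive integer in $\mathfrak m$ is at least $(\mathrm N\mathfrak m)^{1/2}$. So they generate a subgroup of index $\ll h(D)(\mathrm N\mathfrak m)^{1/2+\eps}\ll N^{1/2+\eps}$ in the narrow ray class group.
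\end{proof}

For exotic forms we need a version of Duke's relations whose coefficients do not involve $\chi(p)$, since $\chi$ will vary with the level.

\begin{lemma}\label{lem:amplifier}
Let $f$ be a weight one newform of level $N$ with real nebentypus, and let $p\nmid N$. Then
\begin{align*}
\lambda_f(p^4)-2\lambda_f(p^8)+2\lambda_f(p^{12})&\ge3-\sqrt5&&\text{if $f$ is icosahedral,}\\
-\lambda_f(p^4)+2\lambda_f(p^8)&\ge1&&\text{if $f$ is tetrahedral or octahedral.}
\end{align*}
\end{lemma}

\begin{proof}
Let $e^{2i\theta}$ be the ratio of the eigenvalues of $\sigma_f(\mathrm{Frob}_p)$. It has order $1,2,3$, or $5$ in the first case, and order at most $4$ in the second. Since $\chi(p)^2=1$, we have $\lambda_f(p^j)=\sin((j+1)\theta)/\sin\theta$ whenever $4\mid j$. For the orders $1,2,3,4,5$, the triple $(\lambda_f(p^4),\lambda_f(p^8),\lambda_f(p^{12}))$ is therefore
\[
(5,9,13),\quad(1,1,1),\quad(-1,0,1),\quad(-1,1,-1),\quad\big(0,-1,\tfrac{1\pm\sqrt5}2\big),
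\]
respectively. Both inequalities follow.
\end{proof}

\section{Poincar\'e series on $\mathrm{SL}_2(\R)$}\label{sec:poincare}

Let $G=\mathrm{SL}_2(\R)$, and put
\[
\mathsf n(x)=\mat1x01,\quad\mathsf a(y)=\mat{\sqrt y}00{1/\sqrt y},\quad\mathsf k(\theta)=\mat{\cos\theta}{\sin\theta}{-\sin\theta}{\cos\theta},\quad\mathsf w(u)=\mat0{-1/u}u0.
\]
We use the coordinates $g=\mathsf n(x)\mathsf a(y)\mathsf k(\theta)$ and $z=x+iy$, and the Haar measure $dg=y^{-2}dx\,dy\,d\theta$. Let $\Gamma_\infty=\mathsf n(\Z)$. A \emph{seed} is a smooth compactly supported function $\phi$ on $(0,\infty)\times\R/2\pi\Z$. For real $m\ne0$, put
\[
\phi_m(g)=|m|^{-1/2}e(mx)\,\phi(|m|y,\theta).
\]
Then $\int_{\Gamma_\infty\backslash G}|\phi_m|^2dg=\iint|\phi|^2y^{-2}dy\,d\theta=:\|\phi\|^2$ for every $m$. Our Poincar\'e series will be sums of left translates of $\phi_m$. Their inner products unfold into the following integrals.

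\begin{lemma}\label{lem:orbital}
Let $\phi,\phi'$ be seeds, and let $\gamma\in G$ have $c\ne0$. Then
\begin{equation}\label{eq:orbital}
\int_G\phi_m(\gamma g)\overline{\phi'_n(g)}\,dg=e\Big(\frac{m\alpha+n\delta}c\Big)\frac1{\sqrt{|mn|}}\,I\Big(\frac c{\sqrt{|mn|}}\Big),
\end{equation}
where $I(u)=\int_G\phi_{\operatorname{sgn}m}(\mathsf w(u)g)\overline{\phi'_{\operatorname{sgn}n}(g)}\,dg$. If $\phi$ and $\phi'$ are supported on $y\asymp Y$ and are $O(Y^{1/2})$, then $I(u)\ll1/|u|$, and $I(u)=0$ unless $|u|\ll1/Y$.
\end{lemma}

\begin{proof}
The identity follows from $\gamma=\mathsf n(\alpha/c)\mathsf w(c)\mathsf n(\delta/c)$ and $\mathsf a(|m|)\mathsf w(c)\mathsf a(|n|)^{-1}=\mathsf w(c/\sqrt{|mn|})$. Now write $uz=\varrho e^{it}$ with $\varrho>0$, and let $(x',y',\theta')$ be the coordinates of $\mathsf w(u)g$. Then
\begin{equation}\label{eq:polar}
y=\frac{\varrho\sin t}u,\quad y'=\frac{\sin t}{u\varrho},\quad x=y\cot t,\quad x'=-y'\cot t,\quad\theta'=\theta-t,\quad dg=\frac{d\varrho\,dt\,d\theta}{\varrho\sin^2t}.
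\end{equation}
On the support of the integrand, $\varrho\asymp1$ and $|\sin t|\asymp|u|Y$. This gives the remaining claims.
\end{proof}

For a seed concentrated near $\theta=0$, we can identify the oscillation of $I(u)$ exactly. Fix, once and for all, a nonzero seed $\phi^\circ=\varpi_1(y)\varpi_2(\theta)$ with $\varpi_1,\varpi_2\ge0$ supported in $[1,2]$ and $[-\pi/8,\pi/8]$.

\begin{lemma}\label{lem:germ}
Let $\phi=\phi'=\phi^\circ$ and $m,n>0$. Then $I(u)=u^{-1/2}e(-2/u)J(u)$ for $u>0$, where $J$ is smooth on $[0,\infty)$ and vanishes for $u\ge1$.
\end{lemma}

\begin{proof}
Let $\varpi(t)=\int\varpi_2(\theta-t)\varpi_2(\theta)\,d\theta$. Only $0<t\le\pi/4$ contributes in \eqref{eq:polar}, so we may substitute $\sin t=us$. With $R=\sqrt{1-u^2s^2}$, this gives
\[
I(u)=\frac1u\iint e\Big(-\frac{(\varrho+\varrho^{-1})R}u\Big)\frac{\varpi_1(s\varrho)\varpi_1(s/\varrho)\varpi(\arcsin us)}{\varrho s^2R}\,d\varrho\,ds.
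\]
On the support, $1\le s\le2$ and $us\le2^{-1/2}$. Replace $\varrho$ by $v=(\varrho^{1/2}-\varrho^{-1/2})R^{1/2}$. The phase becomes $-2/u+2us^2/(1+R)-v^2/u$, and its middle term is smooth at $u=0$. After integrating over $s$, we get
\[
e(2/u)I(u)=\frac1u\int e(-v^2/u)B(u,v)\,dv=\frac{e(-1/8)}{\sqrt{2u}}\int e(u\eta^2/4)\widehat B(u,\eta)\,d\eta
\]
for some $B\in C_c^\infty(\R^2)$, where $\widehat B$ is its Fourier transform in $v$. The last integral is smooth in $u$.
\end{proof}

\section{An explicit formula for the sum over the level}\label{sec:formula}

For any integer $q\ge1$ and $\mu\in\Z/q\Z$, let
\[
\Theta_\mu(z,\zeta)=\sum_{r\equiv\mu\bmod q}e(r^2z/q+2r\zeta),
\]
and let $\Theta$ be the column vector with these entries. Let $j(\gamma,z)=\leg c\delta\epsilon_\delta^{-1}(cz+\delta)^{1/2}$ be the automorphy factor of $\sum_re(r^2z)$ on $\Gamma_0(4)$. Here $\epsilon_\delta$ is $1$ or $i$ according as $\delta\equiv1$ or $3\pmod4$. Write $\mathbf e_\mu$ for the standard basis of $\C[\Z/q\Z]$, and $\mathbf 1=\sum_\mu\mathbf e_\mu$. The next formula is classical (see \cite[\S5]{EZ} and \cite{shintani}). The normalization is checked in the appendix.

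\begin{formula}\label{form:weil}
There is a unitary representation $\rho_q$ of $\Gamma_0(4)$ on $\C[\Z/q\Z]$ such that
\[
\Theta\Big(\gamma z,\frac\zeta{cz+\delta}\Big)=e\Big(\frac{qc\zeta^2}{cz+\delta}\Big)j(\gamma,z)\,\rho_q(\gamma)\Theta(z,\zeta).
\]
We have $\rho_q(\mathsf n(1))\mathbf e_\mu=e(\mu^2/q)\mathbf e_\mu$, and $\rho_q(\gamma)\mathbf 1=\leg q\delta\mathbf 1$ if $q\mid\beta$. For $c>0$ and integers $a,b$,
\[
\langle\rho_q(\gamma)\mathbf e_b,\mathbf e_a\rangle=\leg c\delta\frac{\epsilon_\delta\,e(-1/8)}{\sqrt{2qc}}\sum_{\ell\bmod c}e\Big(\frac{\alpha(a+q\ell)^2-2b(a+q\ell)+\delta b^2}{qc}\Big).
\]
\end{formula}

Fix $W$, a real character $\chi_1$ modulo $W$, and a finitely supported sequence $(\xi_a)_{a\ge1}$. Let $\Gamma=\Gamma_0(W)$ and $\rho(\gamma)=\chi_1(\delta)\rho_q(\gamma)$. For every integer $q\ge1$, define
\[
\mathbf P_q(g)=\sum_a\xi_a\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\phi^\circ_{a^2/q}(\gamma g)\,\rho(\gamma)^{-1}\mathbf e_a.
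\]
Then $\mathbf P_q(\gamma g)=\rho(\gamma)\mathbf P_q(g)$, and $\mathbf P_q$ has compact support modulo $\Gamma$. We first show that its $L^2$ norm on $\Gamma\backslash G$ controls the weight one newforms.

\begin{lemma}\label{lem:bessel}
Let $q$ be squarefree, and coprime to $W$ and to every $a$ with $\xi_a\ne0$. Then
\[
\sum_f\Big|\sum_a\xi_a\overline{\lambda_f(a^2)}\Big|^2\ll(Wq)^{1+\eps}\|\mathbf P_q\|^2,
\]
where $f$ runs over the forms in $\cB(W,q)$ with nebentypus \eqref{eq:chi1}.
\end{lemma}

\begin{proof}
Let $\Gamma'=\{\gamma\in\Gamma:q\mid\beta\}$. The top row identifies $\Gamma'\backslash\Gamma$ with $\mathbb P^1(\Z/q\Z)$. The functions
\[
P^*(g)=\langle\mathbf P_q(g),\mathbf 1\rangle\qquad\text{and}\qquad f^\flat(g)=(y/q)^{1/2}e^{i\theta}f(z/q)
\]
both transform under $\Gamma'$ by $\chi$. The $f^\flat$ are mutually orthogonal on $\Gamma'\backslash G$, and $\|f^\flat\|^2\ll(Wq)^{1+\eps}$ by (F2).

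First we bound $\|P^*\|$. For any vector $\mathbf v$,
\[
\sum_{j\bmod q}|\langle\rho(\mathsf n(j))\mathbf v,\mathbf 1\rangle|^2=q\sum_{n\bmod q}\Big|\sum_{\mu^2\equiv n}\mathbf v_\mu\Big|^2\le q\,2^{\omega(q)}|\mathbf v|^2.
\]
The same bound holds with the cosets $\Gamma'\mathsf n(j)$ replaced by $\Gamma'\mathsf n(j)\gamma_0$, for any $\gamma_0\in\Gamma$. Averaging over $\gamma_0$ modulo $q$ covers all cosets equally often. So $\sum_{\gamma\in\Gamma'\backslash\Gamma}|\langle\rho(\gamma)\mathbf v,\mathbf 1\rangle|^2\le[\Gamma:\Gamma']2^{\omega(q)}|\mathbf v|^2$, and hence
\begin{equation}\label{eq:frame}
\|P^*\|^2\ll q^{1+\eps}\|\mathbf P_q\|^2.
\end{equation}

Next, put $F_a(g)=\sum_{\gamma\in\Gamma'\backslash\Gamma}f^\flat(\gamma g)\langle\rho(\gamma)^{-1}\mathbf 1,\mathbf e_a\rangle$. Unfolding gives
\[
\langle P^*,f^\flat\rangle=\sum_a\xi_a\int_{\Gamma_\infty\backslash G}\phi^\circ_{a^2/q}\,\overline{F_a}\,dg.
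\]
So we need the coefficient of $e(a^2x/q)$ in $F_a$. Suppose $d=(\alpha,q)>1$. Then $\gamma\mathsf n(q/d)\gamma^{-1}$ lies in $\Gamma'$ and has lower right entry $\equiv1\pmod{Wq}$. Thus $f^\flat(\gamma g)$ has period $q/d$ in $x$, and it does not contribute because $(a,q)=1$. The remaining cosets are the $\Gamma'\mathsf n(j)$. Together they contribute $q\lambda_f(a^2)(y/q)^{1/2}e^{-2\pi a^2y/q}e^{i\theta}$. Therefore
\[
\langle P^*,f^\flat\rangle=\kappa\sqrt q\sum_a\xi_a\overline{\lambda_f(a^2)},\qquad\kappa=\iint\phi^\circ(y,\theta)y^{-3/2}e^{-2\pi y-i\theta}\,dy\,d\theta.
\]
The constant $\kappa$ has positive real part. Bessel's inequality and \eqref{eq:frame} now give the lemma.
\end{proof}

Since $\|\mathbf P_q\|^2\ge0$ is defined for all integers $q\ge 1$, we may sum it smoothly over $q$. For a real character $\nu$ modulo $c$ and $h\in\Z$, define
\[
\cK_h(a,b;c,\nu)=\sideset{}{^*}\sum_{\delta\bmod c}\ \sum_{\substack{\ell\bmod c\\ \ell^2\equiv h\delta\bmod c}}\nu(\delta)\,e\Big(\frac{b\ell-a\bar\delta\ell}c\Big).
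\]
When $W\mid c$ and $\nu=\nu_0\leg c\cdot$ for a given real character $\nu_0$ modulo $W$, we write simply $\cK_h(a,b;c)$.

\begin{formula}\label{form:sum}
For real-valued $V\in C_c^\infty(0,\infty)$,
\[
\sum_{q\ge1}V(q)\|\mathbf P_q\|^2=\|\phi^\circ\|^2\|\xi\|_2^2\sum_{q\ge1}V(q)+\operatorname{Re}\big(E(\chi_1)+iE(\chi_1\chi_{-4})\big),
\]
where $\chi_{-4}$ is the nontrivial character modulo $4$ and
\[
E(\nu_0)=\sum_{a,b}\frac{\xi_a\bar\xi_b}{\sqrt{ab}}\sum_{\substack{c\ge1\\ W\mid c}}\ \sum_{h\in\Z}\frac{\cK_h(2a,2b;c)}c\int_0^\infty V(v)J\Big(\frac{vc}{ab}\Big)e\Big(-\frac{vh}c\Big)dv.
\]
\end{formula}

\begin{proof}
Unfold $\|\mathbf P_q\|^2$ into a sum over $\gamma\in\Gamma_\infty\backslash\Gamma/\Gamma_\infty$. The identity contributes $\|\phi^\circ\|^2\|\xi\|_2^2$. Its negative contributes nothing, because of the support of $\varpi_2$. The terms with $c<0$ are the complex conjugates of those with $c>0$, under $(\gamma,a,b)\mapsto(\gamma^{-1},b,a)$.

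The double cosets with $c>0$ are indexed by $c\equiv0\pmod W$ and a unit $\delta$ modulo $c$. By \eqref{eq:orbital}, each contributes the sum over $a,b$ of $\xi_a\bar\xi_b$ times
\[
\overline{\langle\rho(\gamma)\mathbf e_b,\mathbf e_a\rangle}\ e\Big(\frac{\alpha a^2+\delta b^2}{qc}\Big)\frac q{ab}\,I\Big(\frac{qc}{ab}\Big).
\]
Insert Formula \ref{form:weil} and Lemma \ref{lem:germ}. The phases containing $\alpha a^2$ and $\delta b^2$ cancel. The phase $e(2ab/qc)$ from the matrix coefficient cancels the phase of $I$. What remains is
\[
\frac{e(1/8)\,\bar\epsilon_\delta\,\chi_1(\delta)\leg c\delta}{c\sqrt{2ab}}\,J\Big(\frac{qc}{ab}\Big)\sum_{\ell\bmod c}e\Big(\frac{2b\ell-2a\bar\delta\ell-q\bar\delta\ell^2}c\Big).
\]
Now $\sqrt2\,e(1/8)\bar\epsilon_\delta=1+i\chi_{-4}(\delta)$. Finally, multiply by $V(q)$ and apply Poisson summation in $q$. The dual frequencies are the fractions $h/c$ with $h\equiv\bar\delta\ell^2\pmod c$, which gives the formula.
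\end{proof}

\section{Sums of Kloosterman sums}\label{sec:dual}

If $(h,c)=1$, then $\cK_h(a,b;c)=\nu(h)S(-ha,b;c)$. The general case is as follows, and is proved in the appendix. For a factorization $c=c_0c'$ into coprime parts, we write $\nu=\nu_{c_0}\nu_{c'}$.

\begin{formula}\label{form:K}
Let $W\mid c$ and $\nu=\nu_0\leg c\cdot$. Write $c=c_0c'$, where $c_0$ is the product of the $p^{v_p(c)}$ with $v_p(c)\le v_p(4h)$. (So $c_0=c$ if $h=0$.) Put $\cK^\flat(a,b)=\cK_h(a,b;c_0,\nu_{c_0})$.
\begin{enumerate}
\item[(a)] $\cK_h(a,b;c)$ vanishes unless $c_0$ is powerful and $\prod_{p\mid c'}p^{v_p(h)}=g_1^2$ for some $g_1\mid(a,b)$. In that case, with $c'=g_1^2c_1$ and $h=g_1^2h'$,
\[
\cK_h(a,b;c)=\cK^\flat(a,b)\,\nu_{c'}(h')\,g_1^3\,S(-h'\bar c_0a/g_1,\ \bar c_0b/g_1;\ c_1).
\]
\item[(b)] If $\kappa$ is a unit modulo $c_0$ with $\kappa\equiv1\pmod{(4,c_0)}$, then $\cK^\flat(\kappa a,b)=\cK^\flat(a,\kappa b)=\nu_{c_0}(\kappa)\cK^\flat(a,b)$.
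\item[(c)] $|\cK^\flat(a,b)|\le c_0g_0$, where $g_0$ is the largest common divisor of $a$ and $b$ with $g_0^2\mid c_0$.
\end{enumerate}
\end{formula}

We need cancellation in the sum over $c$. Given $U>0$ and $A\ge1/2$, call $F(u,a,b)$ a \emph{weight} if it is smooth on $(0,\infty)\times[A/2,4A]^2$, is supported on $U\le u\le2U$, and satisfies $(u\partial_u)^i(a\partial_a)^j(b\partial_b)^lF\ll_{i,j,l}1$. In a family of weights these bounds are understood to be uniform.

\begin{lemma}\label{lem:dual}
Let $r,s,M$ be positive integers with $(r,s)=1$, and let $\psi$ be a real character modulo $r$. Let $\ff$ be the product of the primes $p$ such that $\psi$ is ramified at $p$ and $v_p(M)=v_p(r)$. Let $|\xi_a|,|\xi'_a|\le\eta_a$, where $\eta$ is supported on $[A,2A]$, and put
\[
\cN=\|\eta\|_2^2+\Big(\frac{UMA}{rs}\Big)^{1/2}\|\eta\|_1\sum_a\eta_a\frac{(a,\ff)}\ff.
\]
Let $K\ge1$, let $F_k$ be weights, and let $Z\ge2$ exceed $r,s,M,A,K,U,1/U$. Then
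\[
\sum_{\substack{k\le K\\(k,Mrs)=1}}\Bigg|\sum_{a,b}\xi_a\bar\xi'_b\sum_{\substack{c\ge1,\ s\mid c\\(c,r)=1}}\psi(c)\frac{S(\pm Mka\bar r,Mkb;c)}{c\sqrt r}F_k\Big(\frac{c\sqrt r}{Mk\sqrt{ab}},a,b\Big)\Bigg|\ll Z^\eps K\Big(1+\frac1U\Big)\cN.
\]
\end{lemma}

\begin{proof}
Put $Y=1/U$. For integers $m\ne0$ and a seed $\phi\ll Y^{1/2}$ supported on $y\asymp Y$, let
\[
P_m(\phi)(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(rs)}\psi(\delta)\phi_m(\gamma g).
\]
This is smooth and compactly supported modulo $\Gamma_0(rs)$. If $\psi$ is trivial, it is orthogonal to the constants.

\emph{Step 1: norms.} We claim that for every $d\ge1$,
\begin{equation}\label{eq:norm}
\Big\|\sum_{d\mid a}\xi_aP_{\pm Ma/d}(\phi)\Big\|^2\ll Z^\eps\cN.
\end{equation}
We have $\|\phi\|\ll1$. So by unfolding and Lemma \ref{lem:orbital}, the left side is
\[
\ll\|\eta\|_2^2+\sum_{d\mid a,\ d\mid b}\eta_a\eta_b\sum_{n\ll UMA/rs}\frac{|S_\psi(Ma/d,Mb/d;rsn)|}{rsn}.
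\]
If $p\mid\ff$ and $p\nmid n$, the factor of $S_\psi$ at $p$ is a complete sum of a nontrivial character, and it vanishes. So we may assume $\ff\mid n$. Let $M'=M/(M,r)$, which is coprime to $\ff$. Then $(Ma,rsn)\le rs\,(M'a,n)$, so by (F3) the summand is $\ll Z^\eps(M'a,n)^{1/2}n^{-1/2}$. Summing over the multiples $n$ of $\ff$ gives \eqref{eq:norm}.

\emph{Step 2: the average over $k$.} For $(n,rs)=1$, let
\[
(T_nP)(g)=n^{-1/2}\sum_{\alpha\delta=n}\psi(\alpha)\sum_{\beta\bmod\delta}P\big(n^{-1/2}\mat\alpha\beta0\delta g\big)
\]
be the normalized Hecke operator, so that $T_n^*=\psi(n)T_n$. Its usual action on Fourier coefficients says that $T_n^*P_m=\sum_{d\mid(m,n)}\psi(d)P_{mn/d^2}$. By M\"obius inversion, and since $(k,M)=1$,
\begin{equation}\label{eq:hecke}
\sum_a\xi_aP_{\pm Mka}=\sum_{d\mid k}\mu(d)\psi(d)\,T_{k/d}^*\sum_{d\mid a}\xi_aP_{\pm Ma/d}.
\end{equation}
Let $\Omega=y^2(\partial_x^2+\partial_y^2)-y\partial_x\partial_\theta$ be the Casimir operator. The orthogonal complement of the constants decomposes into cusp forms and unitary Eisenstein series. So for $P$ in this complement and any $\Lambda\ge1$, (F4) gives
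\begin{equation}\label{eq:RS}
\sum_{n\le K,\ (n,rs)=1}\|T_nP\|^2\ll K(Z\Lambda)^\eps\big(\|P\|^2+\Lambda^{-2}\|\Omega P\|^2\big).
\end{equation}
Now $\Omega P_m(\phi)=P_m(\phi^\sharp)$ for a seed $\phi^\sharp$ that depends only on $\phi$ and the sign of $m$. Suppose $\phi^\sharp\ll\Lambda Y^{1/2}$. Then \eqref{eq:norm} applies to both $\phi$ and $\phi^\sharp/\Lambda$. Apply Cauchy--Schwarz to the sum over $d$ in \eqref{eq:hecke}, and then \eqref{eq:RS} with $K/d$ in place of $K$. We obtain
\begin{equation}\label{eq:knorm}
\sum_{\substack{k\le K\\(k,Mrs)=1}}\Big\|\sum_a\xi_aP_{\pm Mka}(\phi)\Big\|^2\ll(Z\Lambda)^\eps K\cN.
\end{equation}

\emph{Step 3: the sum as an inner product.} Consider the Atkin--Lehner coset of matrices
\[
\mat{\alpha\sqrt r}{\beta/\sqrt r}{c\sqrt r}{\delta\sqrt r},\qquad\alpha,\beta,c,\delta\in\Z,\quad s\mid c,\quad r\alpha\delta-\beta c=1.
\]
It is both a left and a right coset of $\Gamma_0(rs)$. Multiplying on either side by $\gamma\in\Gamma_0(rs)$ multiplies $\psi(c)$ by the value of $\psi$ at the lower right entry of $\gamma$. Let $\widetilde P_m(\phi)(g)$ be the sum of $\psi(c)\phi_m(\gamma g)$ over $\gamma$ in this coset modulo $\Gamma_\infty$. Up to sign, it is the image of $P_m(\phi)$ under the Atkin--Lehner operator. So it lies in the same Hilbert space and also satisfies \eqref{eq:knorm}. For $n>0$, unfolding and \eqref{eq:orbital} give
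\begin{equation}\label{eq:inner}
\langle\widetilde P_m(\phi),P_n(\phi')\rangle=(\text{terms with }c=0)+\sum_{\substack{c\ne0,\ s\mid c\\(c,r)=1}}\psi(c)\frac{S(m\bar r,n;|c|)}{\sqrt{|mn|}}\,I\Big(\frac{c\sqrt r}{\sqrt{|mn|}}\Big).
\end{equation}
The right side is linear in the kernel $\Phi=\phi(y',\theta')\overline{\phi'(y,\theta)}$. The terms with $c=0$ involve only the values of $\Phi$ with $\theta-\theta'\in\pi\Z$.

We now choose a kernel. Guided by \eqref{eq:polar}, put $t=\theta-\theta'$, $\varrho=\sqrt{y/y'}$, and $u=\sin t/\sqrt{yy'}$. Fix a smooth function $B(\varrho,t)$ supported in $[1,2]\times[\pi/3,2\pi/3]$ with $2\pi\iint B\,\varrho^{-1}\sin^{-2}t\,d\varrho\,dt=1$. Let
\[
\Phi=e\big((\pm y'+y)\cot t\big)\cdot u^{-1}F_k(u,a,b)B(\varrho,t).
\]
By \eqref{eq:polar}, the first factor cancels the phase $e(\pm x'-x)$ in the definition of $I$. So for this kernel, $I(u)=u^{-1}F_k(u,a,b)$ for $u>0$, $I(u)=0$ for $u<0$, and the terms with $c=0$ vanish. With $m=\pm Mka$ and $n=Mkb$, the right side of \eqref{eq:inner} is then exactly the sum over $c$ in the lemma.

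\emph{Step 4: separation of variables.} The kernel $\Phi$ is supported on $y,y'\asymp Y$. Its first factor does not depend on $k$, and is a function of only the two variables $(\pm y'+y)/Y$ and $t$. After a smooth cutoff, its derivatives of order $j$ in these variables are $O((1+Y)^j)$. By Parseval and Cauchy--Schwarz, its Fourier coefficients $C_\iota$, $\iota\in\Z^2$, satisfy $\sum_\iota|C_\iota|(1+|\iota|)^\eps\ll(1+Y)^{1+\eps}$.

The second factor is $Y$ times a function of $y/Y$, $y'/Y$, $t$, $a/A$, $b/A$ with bounded derivatives. After a smooth cutoff in $a$ and $b$, this function has Fourier coefficients that decay rapidly, uniformly in $k$.

Multiplying the two Fourier series, we obtain for $a,b\in[A,2A]$ an expansion
\[
\Phi=\sum_\iota C_{\iota,k}\,e(\lambda_\iota a)\,\overline{e(\lambda'_\iota b)}\,\phi_\iota(y',\theta')\overline{\phi'_\iota(y,\theta)},\qquad\sum_\iota\sup_k|C_{\iota,k}|\,(1+|\iota|)^\eps\ll(1+Y)^{1+\eps},
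\]
with $\lambda_\iota,\lambda'_\iota$ real. Each of $\phi_\iota,\phi'_\iota$ is $Y^{1/2}$ times a fixed cutoff in $y/Y$, times an exponential in $(y/Y,\theta)$ of frequency $O(|\iota|)$. So \eqref{eq:knorm} applies to them with $\Lambda=Z^2(1+|\iota|)^2$. For each $\iota$, absorb the exponentials in $a$ and $b$ into $\xi$ and $\xi'$. Then use \eqref{eq:inner}, Cauchy--Schwarz, and \eqref{eq:knorm}. Summing over $\iota$ proves the lemma.
\end{proof}

For squarefree $h$ we will apply the lemma with $r$, $M$, and $\ff$ all about $|h|$. The average over $k$ is what handles the square factors of $h$.

\begin{proposition}\label{prop:dual}
Let $H\ge1$, let $\xi$ be supported on $[A,2A]$, let $F_h$ be weights, and let $Z\ge2$ exceed $W,H,A,U,1/U$. Then
\[
\sum_{H\le|h|<2H}\Bigg|\sum_{a,b}\xi_a\bar\xi_b\sum_{\substack{c\ge1\\W\mid c}}\frac{\cK_h(a,b;c)}cF_h\Big(\frac c{\sqrt{|h|ab}},a,b\Big)\Bigg|\ll Z^\eps\Big(1+\frac1U\Big)\big(H^{3/2}\|\xi\|_2^2+(HUA)^{1/2}\|\xi\|_1^2\big).
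\]
\end{proposition}

\begin{proof}
\emph{Step 1: splitting the sum over $c$.} Fix $h$, and use the notation $c=c_0g_1^2c_1$ of Formula \ref{form:K}. Split the sum according to the powerful number $c_0\mid4h$ and the set of primes of $hW$ that divide $c'$. This fixes $g_1$. Write
\[
|h|=g_1^2k^2h_1,
\]
where $k^2$ is the product of the $p^{v_p(h)}$ with $p\nmid c$ and $v_p(h)$ even. Put
\[
(r,M_0)=(h_1,\ h_1/c_0)\ \text{ if $c_0$ is odd},\qquad(r,M_0)=(16h_1,\ 4h_1/c_0)\ \text{ if $c_0$ is even}.
\]
In both cases $M_0^2/r=h_1/c_0^2$ and $M_0/r\le1/c_0$. The conditions on $c_1$ are now $(c_1,rk)=1$ and $s_1\mid c_1$. Here $s_1$ is an integer dividing $8hW$, composed of the chosen primes. With $a'=a/g_1$ and $b'=b/g_1$, we have
\[
S(-h'\bar c_0a',\bar c_0b';c_1)=S(\pm M_0ka'\bar r,M_0kb';c_1),\qquad\frac c{\sqrt{|h|ab}}=\frac{c_1\sqrt r}{M_0k\sqrt{a'b'}},
\]
where the sign is that of $-h$.

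\emph{Step 2: the characters.} We track how $\nu_{c_0}$ and $\nu_{c'}(h')$ depend on $c_1$. The components of $\nu_0$ are fixed, so only $\leg c\cdot$ matters. If $c_0$ is odd, its two components are $\leg\cdot{c_0}$ and $\leg{\chi_{-4}(c_0)c'}\cdot$. Then $\nu_{c_0}$ is fixed, and $\nu_{c'}(h')$ is a fixed sign times $\leg{c_1}{h_1}$.

If $c_0$ is even, the components are $\leg{\chi_{-4}(c_1)c_0}\cdot$ and $\leg\cdot{c'}$. Then $\nu_{c_0}$ depends only on $c_1$ modulo $4$, and $\nu_{c'}(h')$ is a fixed sign times $\leg{\operatorname{sgn}(h)h_1}{c_1}$. In this case we fix $c_1$ modulo $4$, and detect this condition by characters modulo $4$.

Either way, $\cK^\flat$ becomes independent of $c_1$, and the sum over $c_1$ is twisted by a real character $\psi$ modulo $r$. This character is ramified at every odd $p$ with $v_p(h_1)$ odd.

\emph{Step 3: two further splittings.} Restrict $a$ and $b$ each to one orbit modulo $c_0$ of the units in Formula \ref{form:K}(b). There are at most $2\tau(c_0)$ orbits. This fixes $g_0$. By parts (b) and (c), $\cK^\flat(a,b)$ is now a constant of size at most $c_0g_0$, times a sign depending on $a$, times a sign depending on $b$.

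Next, remove the condition $(c_1,k)=1$ by inserting $\sum_{d\mid(c_1,k)}\mu(d)$. For each squarefree $d\mid k$, write $k=k_1k_2$ with $\rad k_1=d$ and $(k_2,d)=1$. Put
\[
s=s_1d,\qquad M=M_0k_1,\qquad h_*=g_1^2k_1^2h_1=|h|/k_2^2.
\]
Then $k_2$ is coprime to $h_*W$, and hence to $Mrs$. Also $h$ modulo $c_0$ does not depend on $k_2$, because $c_0\mid4h_*$ and $k_2$ is odd. Call all the data fixed so far, including the sign of $h$ but excluding $k_2$, a \emph{type}. There are $O(Z^\eps)$ types for each $h_*<2H$.

\emph{Step 4: the estimate.} For each type, apply Lemma \ref{lem:dual} to the sums over $c_1,a',b'$ and $k_2\le K=(2H/h_*)^{1/2}$. The factor in front is at most $c_0g_0\cdot g_1^3\cdot(c_0g_1^2)^{-1}\sqrt r=g_0g_1\sqrt r$. We have $g_1\sqrt rK\ll\sqrt H/k_1$ and $M/(rs)\le k_1/(c_0d)$. So the type contributes
\begin{equation}\label{eq:type}
\ll Z^\eps\Big(1+\frac1U\Big)\sqrt H\Bigg(g_0\sum_{g_0\mid a}|\xi_a|^2+(UA)^{1/2}\|\xi\|_1\sum_{g_0g_1\mid a}|\xi_a|\frac{g_0}{\sqrt{c_0k_1d}}\frac{(a,\ff)}\ff\Bigg).
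\end{equation}
Since $g_0^2\mid4h_*$, there are $O(Z^\eps H/g_0^2)$ types with a given $g_0$. So the first terms in the large parentheses sum to $O(Z^\eps H\|\xi\|_2^2)$.

For the second terms, note that every prime $p\mid h_*$ divides one of $g_1$, $k_1$, $c_0$, $\ff$. Indeed, if $p\mid h_1$ and $p\nmid c_0$, then $p$ and $v_p(h_1)$ are odd and $v_p(M)=v_p(r)$. Now $g_1\mid a$, and $k_1d\ge d^2$. Also $c_0$ is powerful, $g_0^2\mid c_0$, and $g_0\mid a$. Comparing prime by prime, we find
\[
\frac{g_0}{\sqrt{c_0k_1d}}\frac{(a,\ff)}\ff\le\frac{(a,\rad h_*)}{\rad h_*}.
\]
Finally,
\[
\sum_{h_*<2H}\frac{(a,\rad h_*)}{\rad h_*}\le(2H)^\eps\prod_p\Big(1+\frac{(a,p)}{p(p^\eps-1)}\Big)\ll(aH)^\eps.
\]
Summing \eqref{eq:type} over all types now proves the proposition.
\end{proof}

\section{A large sieve inequality}\label{sec:sieve}

We first record a bound for the frequency $h=0$. By Formula \ref{form:K}, $\cK_0(a,b;c)$ vanishes unless $c$ is powerful. In that case $c=jn^2$ with $j$ squarefree and $j\mid n$, and $|\cK_0(a,b;c)|\le c\,(a,n)$. Hence
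\begin{equation}\label{eq:zero}
\sum_{\substack{c\le C\\W\mid c}}\frac{|\cK_0(a,b;c)|}c\le\sum_{j\ge1}\ \sum_{\substack{n\le\sqrt{C/j}\\ j\mid n}}(a,n)\le\tau(a)\sqrt C\sum_{j\ge1}\frac{(a,j)}{j^{3/2}}\ll a^\eps\sqrt C.
\end{equation}

\begin{restated}{Theorem \ref{thm:sieve}}
With $q$ restricted to be coprime to every $a$ with $\xi_a\ne0$,
\[
\sideset{}{'}\sum_{Q\le q<2Q}\ \sum_{f\in\cB(W,q)}\Big|\sum_{a\le A}\xi_a\lambda_f(a^2)\Big|^2\ll(WQA)^\eps\,WQ\Big(\Big(Q+\frac{A^2}{Q^2}\Big)\|\xi\|_2^2+(Q+A)^{1/2}\|\xi\|_1^2\Big).
\]
\end{restated}

\begin{proof}
By a dyadic decomposition and Cauchy--Schwarz, we may assume that $\xi$ is supported on $[A,2A]$. We may also fix $\chi_1$ and replace $\xi$ by $\bar\xi$. Put $Z=8WQA$. Take $V(v)=V_0(v/Q)$, where $V_0\ge0$ is smooth, supported in $[1/2,3]$, and equal to $1$ on $[1,2]$. By Lemma \ref{lem:bessel} and Formula \ref{form:sum}, it suffices to show that
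\begin{equation}\label{eq:goal}
E(\nu_0)\ll Z^\eps\big(A^2Q^{-2}\|\xi\|_2^2+(Q+A)^{1/2}\|\xi\|_1^2\big).
\end{equation}

The integral in $E(\nu_0)$ equals $Q\,\Psi(Qc/ab,\,Qh/c)$, where $\Psi(s,t)=\int V_0(v)J(vs)e(-vt)\,dv$. By Lemma \ref{lem:germ}, $\Psi$ vanishes for $s\ge2$, and
\[
(s\partial_s)^i(t\partial_t)^j\Psi(s,t)\ll_{i,j,l}(1+|t|)^{-l}\qquad\text{for all }i,j,l\ge0.
\]
In particular $c\ll A^2/Q$. By \eqref{eq:zero}, the terms with $h=0$ contribute $O(Z^\eps Q^{1/2}\|\xi\|_1^2)$.

Split the other terms into ranges $H\le|h|<2H$, and insert a smooth partition of unity localizing $u=c/\sqrt{4|h|ab}$ to intervals $[U,2U]$. Put $R=A/(Q\sqrt H)$. Then $Qc/ab\asymp U/R$ and $Q|h|/c\asymp1/(UR)$. By the decay of $\Psi$ and the trivial bound $|\cK_h|\le c^2$, the ranges with $UR<Z^{-\eps}$ are negligible in total. So we may assume that
\begin{equation}\label{eq:range}
Z^{-\eps}R^{-1}\le U\ll R.
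\end{equation}
This forces $R^2\gg Z^{-\eps}$, that is, $H\ll Z^\eps A^2/Q^2$. It leaves $O(\log^2Z)$ ranges.

In the variables $(u,a,b)$, both arguments of $\Psi$ are monomials. So the localized function $A(ab)^{-1/2}\Psi$ is a weight, uniformly in $h$. Apply Proposition \ref{prop:dual} to the sequence that takes the value $\xi_a$ at $2a$. Each range contributes
\[
\ll Z^\eps\frac QA\Big(1+\frac1U\Big)\big(H^{3/2}\|\xi\|_2^2+(HUA)^{1/2}\|\xi\|_1^2\big)=Z^\eps\Big(\frac{1+U^{-1}}RH\|\xi\|_2^2+\frac{U^{1/2}+U^{-1/2}}RA^{1/2}\|\xi\|_1^2\Big).
\]
Both fractions on the right are $O(Z^\eps)$ by \eqref{eq:range}. This proves \eqref{eq:goal}.
\end{proof}

\section{How often $\dim S_1^\nw(\Gamma_0(N),\chi)$ is large}\label{sec:large}

We can now prove the main theorem.

\begin{restated}{Theorem \ref{thm:main}}
The sum of $\dim S_1^\nw(\Gamma_0(N),\chi)$ over $N\le X$ and real $\chi$ modulo $N$ is $O(X^{7/4+\eps})$. The same holds for $\dim S_1(\Gamma_0(N),\chi)$.
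\end{restated}

\begin{proof}
We may assume that $X$ is large. By Lemma \ref{lem:dihedral}, the dihedral newforms contribute $O(X^{3/2+\eps})$. To count the exotic ones, fix $W$ and a range $Q\le q<2Q$ with $WQ\le4X$.

Let $L=Q^{1/4}\log^3X$. Divide the primes in $(L,2L]$ into $\lfloor\log_28X\rfloor+1$ sets of nearly equal size. Each set has $\gg L/\log^2X$ elements. Since $Wq<8X$, for each $q$ one of the sets contains no prime dividing $Wq$. So it is enough to fix one such set $\mathcal P$, and to count only those $q$ for which $Wq$ has no prime factor in $\mathcal P$.

For $p\in\mathcal P$, take $(\xi_{p^2},\xi_{p^4},\xi_{p^6})=(1,-2,2)$ to count icosahedral forms, and $(-1,2,0)$ to count the other exotic forms. Let all other $\xi_a$ be $0$. Then $\|\xi\|_1\ll L$, $\|\xi\|_2^2\ll L$, and $A\ll L^6$. By Lemma \ref{lem:amplifier}, each form being counted has $\sum_a\xi_a\lambda_f(a^2)\gg L/\log^2X$. By Theorem \ref{thm:sieve}, the number of these forms is
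\[
\ll X^\eps\,WQ\Big(\frac QL+\frac{L^{11}}{Q^2}+Q^{1/2}+L^3\Big)\ll X^\eps\,WQ^{7/4}\ll X^{7/4+\eps}W^{-3/4}.
\]
The sum of $W^{-3/4}$ over powerful $W$ converges, and there are $O(\log X)$ dyadic values of $Q$. This proves the claim for newspaces.

A newform of level $M$ contributes $\tau(N/M)$ to the dimension at each level $N$ divisible by $M$. Its total contribution to the levels $N\le X$ is $O(XM^{-1}\log X)$. The claim for the full spaces follows by partial summation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prime}]
By Serre \cite[Theorem 7]{serre} and the accompanying description of the dihedral case, a weight one newform of prime level $p$ either has quadratic nebentypus or is octahedral. Kl\"uners \cite{kluners} shows that there are $O(p^{1/2}\log^2p)$ octahedral newforms of level $p$. So the first claim follows from Theorem \ref{thm:main}. The second follows by applying the first in dyadic ranges.
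\end{proof}

\section{Levels in short intervals}\label{sec:short}

For short averages we use only Formula \ref{form:sum} and Weil's bound.

\begin{restated}{Theorem \ref{thm:short}}
For $1\le\Delta\le X$, the sum of $\dim S_1^\nw(\Gamma_0(N),\chi)$ over squarefree $N\in(X,X+\Delta]$ and real $\chi$ modulo $N$ is $O(X^{23/26+\eps}\Delta^{12/13})$.
\end{restated}

\begin{proof}
By Section \ref{sec:dim}, only odd $N$ contribute. So $W=4$ and $q=N$. Take $V(v)=V_1((v-X)/\Delta)$, where $V_1\ge0$ is smooth, supported in $[-1/2,2]$, and equal to $1$ on $[0,1]$. Let $\xi$ be supported on $[A,2A]$. The integral in Formula \ref{form:sum} vanishes unless $c\ll A^2/X$, and it is $O(\Delta(1+|h|\Delta/c)^{-2})$.

For $h\ne0$, Formula \ref{form:K}, (F3), and the inequality $g_0\le\sqrt{c_0}$ give
\[
\cK_h(2a,2b;c)\ll c_0g_1^2\,c^{1/2+\eps}(a,c)^{1/2}.
\]
Here $c_0g_1^2$ divides both $c$ and $4h$. Summing first over $h$ and then over the $O(c^\eps)$ pairs $(c_0,g_1)$, we get
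\[
\sum_{h\ne0}|\cK_h(2a,2b;c)|\,\Delta(1+|h|\Delta/c)^{-2}\ll c^{3/2+\eps}(a,c)^{1/2}.
\]
Together with \eqref{eq:zero}, this yields
\[
\sum_qV(q)\|\mathbf P_q\|^2\ll(XA)^\eps\big(\Delta\|\xi\|_2^2+(\Delta X^{-1/2}+A^2X^{-3/2})\|\xi\|_1^2\big).
\]
By a dyadic decomposition, the same bound holds for $\xi$ supported on $[1,A]$.

Now apply Lemma \ref{lem:bessel} to the sequences of Section \ref{sec:large}, with $L=(\Delta X^{3/2})^{1/13}$. The number of exotic newforms is
\[
\ll X^\eps\big(\Delta X/L+\Delta X^{1/2}+L^{12}X^{-1/2}\big)\ll X^{23/26+\eps}\Delta^{12/13}.
\]
The $O(\Delta X^{1/2+\eps})$ dihedral newforms are within this bound as well.
\end{proof}

\section{Appendix}

We first check the transformation law of the theta functions.

\begin{proof}[Proof of Formula \ref{form:weil}]
The matrices $\mathsf n(1)$ and $\mat{-1}00{-1}$ visibly preserve the span of the $\Theta_\mu$, so suppose that $c>0$. Write $\gamma z=\alpha/c-1/(c(cz+\delta))$, and apply Poisson summation to each class of $r$ modulo $qc$. This gives
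\[
\Theta_a\Big(\gamma z,\frac\zeta{cz+\delta}\Big)=e\Big(\frac{qc\zeta^2}{cz+\delta}\Big)\Big(\frac{cz+\delta}{2iqc}\Big)^{1/2}\sum_{n\in\Z}e\Big(\frac{n^2z}{4q}+n\zeta\Big)\sum_{\substack{r\bmod qc\\ r\equiv a\bmod q}}e\Big(\frac{\alpha r^2-nr+\delta n^2/4}{qc}\Big).
\]
Since $4\mid c$, the shift $r\mapsto r+qc/2$ multiplies the inner sum by $(-1)^n$. So only even $n=2b$ contribute. The shift $r\mapsto r+\delta q$ shows that the inner sum depends only on $b$ modulo $q$. Dividing by $j(\gamma,z)$ gives the stated matrix coefficients.

The $\Theta_\mu(z,\cdot)$ are orthogonal and of equal norm for the invariant inner product on theta functions of index $q$ \cite[\S5]{EZ}. So $\rho_q$ is a unitary representation.

Finally, $\sum_\mu\Theta_\mu(z,\zeta)$ is the theta function for $q=1$ evaluated at $(z/q,\zeta)$. If $q\mid\beta$, it transforms with the factor $j\big(\mat\alpha{\beta/q}{qc}\delta,z/q\big)=\leg q\delta j(\gamma,z)$. Thus $\mathbf 1^{\mathsf T}\rho_q(\gamma)=\leg q\delta\mathbf 1^{\mathsf T}$, and the claim about $\mathbf 1$ follows by unitarity.
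\end{proof}

We then evaluate the sums $\cK_h$.

\begin{proof}[Proof of Formula \ref{form:K}]
By the Chinese Remainder Theorem,
\[
\cK_h(a,b;c)=\cK^\flat(\bar c'a,\bar c'b)\cdot\cK_h(\bar c_0a,\bar c_0b;c',\nu_{c'}).
\]

\emph{The factor at $c_0$.} We have $c_0\mid4h$. So $\kappa h\equiv h\pmod{c_0}$ whenever $\kappa\equiv1\pmod{(4,c_0)}$, and this applies in particular to the square of any unit. Multiplying $\ell$ by a unit therefore preserves the congruence $\ell^2\equiv h\delta$. This gives $\cK^\flat(\kappa a,\kappa b)=\cK^\flat(a,b)$ for every unit $\kappa$, which removes the factors $\bar c'$ above. Combined with the substitution $\delta\mapsto\kappa\delta$, it also proves (b).

Suppose a prime $p$ exactly divides $c_0$. Then $p\nmid W$, since $W$ is powerful and divides $c$. So $p$ is odd, $p\mid h$, and the component of $\nu$ at $p$ is the Legendre symbol. The congruence forces $p\mid\ell$, and the local sum over $\delta$ vanishes. Hence $\cK^\flat=0$ unless $c_0$ is powerful.

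For (c), let $p^j$ exactly divide $c_0$. For each $\delta$, the solutions $\ell$ modulo $p^j$ form at most one residue class modulo $p^{\lceil j/2\rceil}$. Indeed, if $p^j\mid h$, this is the zero class. Otherwise $p=2$ and $j-v_2(h)\in\{1,2\}$. Solutions can then exist only if $v_2(h)=2i$ is even, and when they do, they form the class of $2^i$ modulo $2^{i+1}$.

So if $n^2$ is the largest square dividing $c_0$, the sum over $\ell$ has size at most $n$, and it vanishes unless $b\delta\equiv a\pmod n$. At most $c_0g_0/n$ units $\delta$ modulo $c_0$ satisfy this congruence. This proves (c).

\emph{The factor at $c'$.} Every $p\mid c'$ has $v_p(c')>v_p(4h)$. So $\ell^2\equiv h\delta\pmod{c'}$ has no solutions unless $\prod_{p\mid c'}p^{v_p(h)}$ is a square $g_1^2$. In that case every prime of $c'$ divides $c_1$, and $8\mid c_1$ if $c'$ is even. Hence the real character $\nu_{c'}$ is defined modulo $c_1$.

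The solutions are $\ell=g_1\ell_1$, where $\ell_1$ is a unit modulo $g_1c_1$ and $\ell_1^2\equiv h'\delta\pmod{c_1}$. For these, $\nu_{c'}(\delta)=\nu_{c'}(h')$. Put $\ell_2=\bar\delta\ell_1$ modulo $g_1c_1$. Each pair $(\ell_1,\ell_2)$ with $\ell_1\ell_2\equiv h'\pmod{c_1}$ arises from exactly $g_1$ values of $\delta$. Therefore
\[
\cK_h(a,b;c',\nu_{c'})=\nu_{c'}(h')\,g_1\sum_{\substack{\ell_1,\ell_2\bmod g_1c_1\\ \ell_1\ell_2\equiv h'\bmod c_1}}e\Big(\frac{b\ell_1-a\ell_2}{g_1c_1}\Big).
\]
The last sum vanishes unless $g_1\mid(a,b)$, and then it equals $g_1^2S(-h'a/g_1,b/g_1;c_1)$. Replacing $a,b$ by $\bar c_0a,\bar c_0b$ completes the proof of (a).
\end{proof}

\end{document}
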